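\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Eval}{\textnormal{\textsc{Eval}}}
\newcommand{\TISP}{\mathrm{TISP}}
\newcommand{\RTISP}{\mathrm{RTISP}}

\title{Energy Lower Bounds for Time- and Space-Efficient Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that reversible computation has an inherent cost in time or space. For every constructible bound $s$ with $\lg n\le s=o(n)$, we give a language that a multitape Turing machine decides in time $O(n)$ and space $O(s)$, but on which every machine with these bounds erases $\Omega(n)$ bits. Thus no general reversible simulation has constant overhead in both time and space. Frank and Ammer conjectured this and proved it relative to an oracle. More generally, a machine with time $pn$ and space $\sigma s$ must erase $n/(p\sigma)^{O(\lg p)}$ bits, as long as the denominator is at most $\min(s,n/s)$. For $s=n^\alpha$ with $0<\alpha<1$, it follows that the least overhead $p\sigma$ at which energy can be brought to zero is $2^{\Theta(\sqrt{\lg n})}$. So Bennett's 1989 simulation is optimal up to the constant in the exponent. The bounds are unconditional. They hold for nonuniform randomized machines with any kind of working memory, provided that the input is on a two-way read-only tape.
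\end{abstract}

\section{Introduction}

\paragraph{Landauer cost.}
By Landauer's Principle \cite{Lan61}, a computer releases heat for every bit that it destroys. Li and Vit\'anyi \cite{LV96} proposed trading erased bits against time and space. Demaine, Lynch, Mirano, and Tyagi \cite{DLMT16} developed this into a theory of \emph{semi-reversible} algorithms, in which the number of erased bits is a third resource, called \emph{energy}. They found zero-energy versions of many classic algorithms with only constant-factor overheads in time and space. Other algorithms resisted, and their paper ends by asking for lower bounds. Does any problem force a trade-off among time, space, and energy?

\paragraph{Reversible simulation.}
Either resource can be preserved on its own. Bennett \cite{Ben73} simulates any machine reversibly with constant overhead in time, by storing its history. Lange, McKenzie, and Tapp \cite{LMT00} do so with constant overhead in space, at an exponential cost in time. Between these extremes lie Bennett's recursive checkpointing method \cite{Ben89,LS90} and hybrids of it \cite{Wil00,BTV01}. For a computation with time $t$ and space $s$, checkpointing can keep both overheads within a factor $2^{O(\sqrt{\lg(t/s)})}$. Knill \cite{Kni95} showed that this is optimal among strategies in the associated pebble game, and Li, Tromp, and Vit\'anyi \cite{LTV98} studied the same game with erasures. Pebbling bounds do not constrain arbitrary algorithms, however, as \cite{LMT00} and the tree evaluation algorithm of Cook and Mertz \cite{CM24} both show.

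Frank and Ammer \cite{FA17}, in work dating from 1997, made two conjectures: that the reversible and irreversible time--space classes differ, and that Bennett's method minimizes the space--time product of general reversible simulation. They proved the separation relative to an oracle. They also gave a variant in which the oracle's table is a random-access input, exponentially longer than the memory. Their argument counts probes into the table, and does not apply to a machine that has time to scan its input. Zhandry \cite{Zha24} proved a related black-box bound for quantum computation. For ordinary Turing machines, Condon, Doty, Kornerup, Soloveichik, and Wolpert \cite{CDKSW26} recently listed it as open whether time $t$ and space $s$ can always be simulated reversibly in time $O(t)$ and space $O(s)$.

\paragraph{Our results.}
We show that the answer is no, and we determine the trade-off up to constants in the exponent over a wide range of parameters. The hard problem, $\Eval_s$, is to evaluate an expression built from bitwise AND and XOR that needs at most $s$ bits of stack. The obvious algorithm takes time $O(n)$ and space $O(s)$. Our main result (Theorem~\ref{thm:main}) is that, for all $p,\sigma\ge2$, every machine solving $\Eval_s$ in time $pn$ and space $\sigma s$ has energy
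\[
E\ \ge\ \frac{n}{(p\sigma)^{c_0\lg p}},
\]
provided that the denominator is at most $\min(s,n/s)$. Here $c_0$ is an absolute constant. Table~\ref{tab:summary} compares this with the known upper bounds.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l|l|l|c}
\textbf{Setting} & \textbf{Time} & \textbf{Space} & \textbf{Energy} & \textbf{Result}\\ \hline
\multicolumn{5}{l}{\textbf{Achievable (known)}}\\ \hline
Stack evaluation & $O(n)$ & $O(s)$ & $O(n)$ & \ref{lem:eval}\\
Bennett, linear time & $O(n)$ & $O(sn^{\varepsilon})$ & $0$ & \ref{thm:bennett}\\
Bennett, balanced & $n\,2^{O(\sqrt{\lg n})}$ & $s\,2^{O(\sqrt{\lg n})}$ & $0$ & \ref{thm:bennett}\\
Bennett with erasures & $pn$ & $\sigma s$ & $\le n/\sigma^{\Omega(\lg p)}$ & \ref{thm:bennett}\\ \hline
\multicolumn{5}{l}{\textbf{Necessary (this paper)}}\\ \hline
Constant overheads & $O(n)$ & $O(s)$ & $\Omega(n)$ & \ref{cor:separation}\\
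Linear time & $O(n)$ & $sn^{o(1)}$ & $\ge n^{1-o(1)}$ & \ref{thm:main}\\
Balanced & $n\,2^{o(\sqrt{\lg n})}$ & $s\,2^{o(\sqrt{\lg n})}$ & $\ge n^{1-o(1)}$ & \ref{thm:main}\\
General & $pn$ & $\sigma s$ & $\ge n/\sigma^{O(\lg p)}$ & \ref{cor:tight}
\end{tabular}
\caption{Bounds for $\Eval_s$ when $s=n^\alpha$ and $0<\alpha<1$. In this table $\lg$ is $\log_2$, $\varepsilon>0$ is any constant, and $p$ and $\sigma$ range as in Corollary~\ref{cor:tight}.}
\label{tab:summary}
\end{table}

\paragraph{Consequences.}
The first conjecture of Frank and Ammer holds for multitape Turing machines: $\TISP(n,s)\ne\RTISP(n,s)$ for every constructible $s$ with $\lg n\le s=o(n)$. The range cannot be extended to $s=\Theta(n)$, where \cite{Ben73} gives equality. The second conjecture holds up to the constant in the exponent, for simulations that use at least the time and space of the machine being simulated. For the designer of semi-reversible algorithms, the lesson is that constant-factor overheads in time and space can in general save only a constant factor in energy.

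These statements use the standard convention for sublinear space, in which the input lies on a read-only tape with one two-way head. The working memory may be a word RAM or anything else. We prove nothing for random-access input or for $s\ge n$.

\paragraph{Techniques.}
To add $A\wedge B$ to an accumulator without leaving garbage, one can compute $A$, use $B$, and uncompute $A$. This takes three subroutine calls where an irreversible program takes two. We show that the third call is unavoidable at every level of a formula, so that the cost compounds. The difficulty is that an arbitrary algorithm need not ever hold $A$ or $B$ in memory. It may hold masked values, as in the register programs of Ben-Or and Cleve \cite{BC92}, or spread a value over many calls. We therefore write a run as a product of matrices of norm at most one, with each erased bit costing a factor $\sqrt2$, and bound its correlation with the formula.

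The closest earlier result of this kind is due to Lee, Pyne, and Vadhan \cite{LPV23}. They show that inner product is hard on average for read-once permutation branching programs, which corresponds to one level of our formula read once. Bounds that are independent of the width, for programs with one accepting state, appear in \cite{HPV21}. Treating the input as a register in superposition comes from Ambainis \cite{Amb02}. Our interleaving lemma is in the spirit of product theorems for norms \cite{LSS08} and of completely bounded forms \cite{ABP19}, and cutting the tape goes back to Hennie \cite{Hen65}. The lower bound proofs below do not depend on results from these papers.

\paragraph{Guide.}
Section~\ref{sec:models} defines the machines, the problem, and the matrix programs. Section~\ref{sec:techniques} analyzes one level of a formula, and Section~\ref{sec:formulas} carries out the induction over levels. Section~\ref{sec:machines} converts machines to matrix programs; it uses only Section~\ref{sec:models} and the statement of Theorem~\ref{thm:corr}. Section~\ref{sec:tradeoffs} derives the trade-offs, and Section~\ref{sec:future} lists open problems.

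\section{Energy Models}\label{sec:models}

\subsection{Semi-reversible Machines}

Fix an input length $n$. A \emph{machine} with space $S$ has a memory with at most $2^S$ states, and one head on a read-only tape that holds the input between two end markers. A \emph{configuration} is a head position together with a memory state. The transition rule is an arbitrary partial function taking a configuration and the scanned symbol to the next configuration, with the head moving at most one cell. The machine starts on the left marker in a fixed state. Certain memory states are halting, have no successor, and carry the answer.

On a given input, the \emph{in-degree} of a configuration is the number of configurations, reachable or not, whose successor it is. It depends only on the input symbols within distance one of the head. A step into a configuration of in-degree $D$ has \emph{energy} $\lceil\lg D\rceil$, the number of bits needed to undo it. The machine has time $T$ and energy $E$ if, on every input, it halts within $T$ steps of total energy at most $E$. We do not charge for garbage left in memory at the end. A \emph{randomized} machine is a probability distribution over machines with the same bounds. It decides a language if it is correct with probability at least $2/3$ on each input.

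A multitape Turing machine with work space $S$ is a machine in this sense with space $O(S)$, and if it is reversible then its energy is zero. We write $\TISP(t,s)$ for the languages decided by multitape Turing machines in time $O(t)$ and work space $O(s)$, and $\RTISP(t,s)$ for the reversible analogue.

In \cite{DLMT16}, an operation costs the logarithm of the ratio between the sizes of its domain and range. This agrees with our measure for operations that are evenly many-to-one, such as overwriting a word. For uneven operations the ratio can hide erasure: an operation that clears one word only when a second word has one special value has ratio close to $1$. We therefore charge for the step actually taken.

\subsection{Formula Evaluation}

Let $s=s(n)$ satisfy $\lg n\le s\le n$. Call $s$ \emph{constructible} if a Turing machine can mark off $s(n)$ cells in time $O(n)$ and space $O(s)$. Inputs are strings over $0$, $1$, $\wedge$, $\oplus$, and a blank. An \emph{operand} is a maximal run of bits, and the operators act bitwise. A string of length $n$ belongs to $\Eval_s$ if
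\begin{enumerate}
\item it is a well-formed postfix expression whose operands all have the same length;
\item the usual stack evaluation never holds more than $s(n)$ bits; and
\item its value has an odd number of ones.
\end{enumerate}

\begin{lemma}\label{lem:eval}
If $s$ is constructible, then $\Eval_s\in\TISP(n,s)$.
\end{lemma}
\begin{proof}
Keep the stack on a work tape, and reject on overflow, on malformed input, or on unequal lengths. Each operand is pushed once. Using a second tape, an operator takes time linear in the number of bits by which it shrinks the stack. The total time is $O(n)$.
\end{proof}

Our hard instances are balanced sums of products. Fix an operand length $b$ and positive integers $m_1,\dots,m_d$. A \emph{node} of height $0$, or \emph{leaf}, is a variable in $\{0,1\}^b$ and is its own value. A node $v$ of height $j\ge1$ has $2m_j$ children $A_1,B_1,\dots,A_{m_j},B_{m_j}$ of height $j-1$, and value
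\[
F_v=\bigoplus_{i=1}^{m_j}\bigl(F_{A_i}\wedge F_{B_i}\bigr).
\]
We call $(A_i,B_i)$ a \emph{pair}. The root has height $d$, and all leaves are distinct variables. Expectations are over independent uniform values of the leaves. For $u,y\in\{0,1\}^b$, let $|u|$ be the number of ones in $u$, and let $\chi_u(y)=(-1)^{|u\wedge y|}$. We write $c\subseteq u$ when $c\wedge u=c$.

\subsection{Contraction Programs}

All vector spaces are real, and $\|\cdot\|$ is the Euclidean or operator norm. A \emph{contraction} is an operator of norm at most $1$. A \emph{program} of width $W$ on a node $v$ is a function
\[
\Phi(x)=\bigl\langle\beta,\ G_L(x_{i_L})\cdots G_1(x_{i_1})\,\alpha\bigr\rangle ,
\]
where $i_1,\dots,i_L$ are leaves under $v$, every $G_t(y)$ is a $W\times W$ contraction, and $\|\alpha\|,\|\beta\|\le1$. Its \emph{read sequence} is $\omega=(i_1,\dots,i_L)$, which may be empty. A constant contraction inserted anywhere in the product can be absorbed into a neighboring matrix or vector. Padding with zeros increases the width at will.

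For a node $z$, let $r_\omega(z)$ be the number of maximal runs of consecutive entries of $\omega$ that lie under $z$. If $v$ has height $j$, the \emph{cost} of $\omega$, and of $\Phi$, is
\[
\cost(\omega)=\sum_{h=0}^{j}\ \bigl(\text{average of $r_\omega(z)$ over the nodes $z$ of height $h$ in the subtree of $v$}\bigr).
\]
When $j\ge1$, a \emph{call} to a child of $v$ is a maximal run of $\omega$ under that child. Its cost is measured in the child. We also use ``call'' for the product of the matrices $G_t$ along the run, which is a contraction depending only on the leaves of that child.

\begin{lemma}\label{lem:cost}
\textup{(a)} A nonempty read sequence has cost at least $1$.
\textup{(b)} Cost is subadditive under concatenation.
\textup{(c)} On a node of height $j\ge1$, the calls of $\omega$ have total cost at most $2m_j\cost(\omega)$.
\end{lemma}
\begin{proof}
For (a), the term $h=j$ equals $1$. For (b), concatenation can only merge runs. For (c), let $z$ lie in the subtree of a child. Then $r_\omega(z)$ is the sum of the run counts of $z$ in the calls to that child. At each height below $j$, the subtree of $v$ has $2m_j$ times as many nodes as the subtree of a child.
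\end{proof}

\section{Lower Bound Techniques}\label{sec:techniques}

This section studies a single level of the formula. Suppose that programs of cost below $\theta$ cannot correlate with the value of a child. We show that every pair whose calls cost less than $3\theta$ in total reduces the correlation with the parent by a large factor, however the calls to different pairs are interleaved.

\subsection{Splitting the Calls}

\begin{lemma}\label{lem:split}
Consider a sequence of calls to two nodes, of total cost less than $3\theta$. We can name the nodes $A$ and $B$, and split the sequence into a prefix of \emph{early} calls and a suffix of \emph{late} calls, so that the early calls to $B$ have total cost less than $\theta$, and so do the late calls to $A$.
\end{lemma}
\begin{proof}
If the calls to one node cost less than $\theta$ in total, name it $B$ and make every call early. Otherwise let $B$ be the node whose running total reaches $\theta$ second, and split just before the call at which it does. The early calls to $B$ cost less than $\theta$. The early calls to $A$ cost at least $\theta$, and all the calls to $B$ cost at least $\theta$. This leaves less than $\theta$ for the late calls to $A$.
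\end{proof}

Given calls $U_1,\dots,U_r$ to one node, an \emph{entry product} is a function of the form $\prod_{t}U_t(x)[i_t,j_t]$, with one matrix entry chosen from each call. For width $W$ there are at most $W^{2r}$ entry products, and they take values in $[-1,1]$. When $r=0$ the only one is the constant $1$.

\begin{lemma}\label{lem:entries}
If $f$ and $f'$ are entry products of the same calls, of width $W$ and total cost less than $\theta$, then $ff'$ is a program of width $W^2$ and cost less than $\theta$.
\end{lemma}
\begin{proof}
The case $r=0$ is trivial. Otherwise, with $\mathbf e_i$ denoting the standard basis vectors,
\[
f=\bigl\langle \mathbf e_{i_r},\ U_r\,(\mathbf e_{j_r}\mathbf e_{i_{r-1}}^{\top})\,U_{r-1}\cdots U_2\,(\mathbf e_{j_2}\mathbf e_{i_1}^{\top})\,U_1\,\mathbf e_{j_1}\bigr\rangle .
\]
The inserted matrices are constant contractions. So $f$ is a program whose read sequence is the concatenation of the calls, and its cost is less than $\theta$ by Lemma~\ref{lem:cost}(b). The function $f'$ is a program with the same read sequence. Take the tensor product of the two programs, matrix by matrix.
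\end{proof}

It is essential that multiplying $f$ by $f'$ squares the width and leaves the cost unchanged. Doubling the cost would outweigh the gain from Lemma~\ref{lem:split}.

\subsection{One Product Gate}

For a node $A$, let $\cH_A$ be the space of real functions of its leaves, with inner product $\Ex[fg]$. The next lemma says that a product gate acts almost like an operator of very small norm, if what precedes it knows little about $B$ and what follows it knows little about $A$.

\begin{lemma}\label{lem:gate}
Let $A$ and $B$ be nodes with disjoint leaves, and let $u\in\{0,1\}^b$ have $|u|=w\ge25$. Let $\cF_A\subseteq\cH_A$ and $\cF_B\subseteq\cH_B$ each consist of at most $N$ functions with values in $[-1,1]$. Suppose that for each $V\in\{A,B\}$,
\begin{equation}\label{eq:blind}
\bigl|\Ex[\chi_c(F_V)\,ff']\bigr|\le 2^{-3b-2}N^{-3}\qquad\text{for all $f,f'\in\cF_V$ and all $c$ with $|c|\ge w/32$.}
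\end{equation}
Let $X$ be the operator on $\cH_A\otimes\cH_B$ that multiplies by $\chi_u(F_A\wedge F_B)$. Then $X=Y+Z$, where $\|Y\|\le2^{-w/4}$ and
\[
\bigl|\langle g\otimes g_0,\ Z(f_0\otimes f)\rangle\bigr|\le 2^{-b}/N
\]
for all $g\in\cF_A$, all $f\in\cF_B$, and all $f_0\in\cH_A$ and $g_0\in\cH_B$ with values in $[-1,1]$.
\end{lemma}

\begin{proof}
Put $\tau=2^{-b-1}/N$. For $V\in\{A,B\}$, let $\Gamma_V:\mathbb R^{\cF_V}\to\cH_V$ send each basis vector to the corresponding function. Let $P_V$ be the orthogonal projection onto the span of the left singular vectors of $\Gamma_V$ with singular value greater than $\tau$. Then
\begin{equation}\label{eq:close}
\|(I-P_V)f\|\le\tau\qquad\text{for all } f\in\cF_V .
\end{equation}
Define $Y=(P_A\otimes I)\,X\,(I\otimes P_B)$ and
\[
Z=X-Y=\bigl((I-P_A)\otimes I\bigr)X+(P_A\otimes I)\,X\,\bigl(I\otimes(I-P_B)\bigr).
\]
By \eqref{eq:close}, applied to $g$ in the first term and to $f$ in the second, the stated inner product has absolute value at most $2\tau=2^{-b}/N$.

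It remains to bound $\|Y\|$. Let $D^V_c$ be multiplication by $\chi_c(F_V)$ on $\cH_V$. Every unit vector in the range of $P_V$ equals $\Gamma_V a$ for some $a$ with $\|a\|\le1/\tau$. The matrix $\Gamma_V^{\top}D_c^V\Gamma_V$ has at most $N$ rows and columns, and for $|c|\ge w/32$ its entries are bounded by \eqref{eq:blind}. For such $c$,
\[
\|P_VD_c^VP_V\|\le\tau^{-2}\cdot N\cdot2^{-3b-2}N^{-3}=2^{-b}.
\]
For every other $c$ this norm is at most $1$. The number of $c\subseteq u$ with $|c|<w/32$ is at most $2^{H(1/32)w}\le2^{0.21w}$, where $H$ is the binary entropy function. Since $25\le w\le b$,
\begin{equation}\label{eq:sum}
\sum_{c\subseteq u}\|P_VD_c^VP_V\|\ \le\ 2^{0.21w}+1\ \le\ 2^{w/4}.
\end{equation}

For $a\subseteq u$, let $\Pi_a$ be multiplication by the indicator of $F_A\wedge u=a$ on $\cH_A$. These are mutually orthogonal projections, and $\Pi_a=2^{-w}\sum_{c\subseteq u}\chi_c(a)D_c^A$. By \eqref{eq:sum},
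\begin{equation}\label{eq:angle}
\|P_A\Pi_a\|^2=\|P_A\Pi_aP_A\|\le2^{-3w/4}.
\end{equation}
Because $\chi_u(y\wedge y')=\chi_{u\wedge y}(y')$, we have $X=\sum_{a\subseteq u}\Pi_a\otimes D^B_a$. Hence $Y=\sum_aP_A\Pi_a\otimes D_a^BP_B$, and
\[
Y^{\top}Y=\sum_{c\subseteq u}\Bigl(\sum_{a\subseteq u}\Pi_{a\oplus c}P_A\Pi_a\Bigr)\otimes P_BD^B_cP_B .
\]
For fixed $c$, the terms of the inner sum act on mutually orthogonal subspaces and have mutually orthogonal ranges. So the norm of the inner sum is the largest norm of a term, which is at most $2^{-3w/4}$ by \eqref{eq:angle}. Applying \eqref{eq:sum} to $B$ gives $\|Y\|^2\le2^{-3w/4}\cdot2^{w/4}=2^{-w/2}$.
\end{proof}

\subsection{Interleaved Gates}

The losses at different gates multiply. This is the step that uses reversibility: because all the matrices are contractions, nothing that happens between two gates can restore the lost norm.

\begin{lemma}\label{lem:interleave}
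Let $A_1,B_1,\dots,A_\ell,B_\ell$ be nodes with disjoint leaves, and let $|u|=w\ge25$. Let $\Phi=\langle\beta,U_L\cdots U_1\alpha\rangle$, where $\|\alpha\|,\|\beta\|\le1$ and each $U_t$ is a call of width $W$ to one of these nodes. Suppose that each pair receives at most $r$ calls, and put $N=W^{2r}$. Suppose also that the calls to each pair are split into early and late calls, so that \eqref{eq:blind} holds for the entry products $\cF_{A_i}$ of the late calls to $A_i$ and the entry products $\cF_{B_i}$ of the early calls to $B_i$. Then
\[
\Bigl|\Ex\Bigl[\Phi\cdot\prod_{i=1}^{\ell}\chi_u(F_{A_i}\wedge F_{B_i})\Bigr]\Bigr|\le2^{-\ell w/5}.
\]
\end{lemma}

\begin{proof}
Work in $\mathbb R^W\otimes\bigotimes_i(\cH_{A_i}\otimes\cH_{B_i})$, the space of $\mathbb R^W$-valued functions of all the leaves. Applying $U_t(x)$ at every point $x$ defines a contraction $\widehat U_t$ on this space. Let $X_i=Y_i+Z_i$ be the operators of Lemma~\ref{lem:gate} for pair $i$, extended by the identity on the other factors. Each $X_i$ multiplies pointwise by a scalar, so it commutes with every $\widehat U_t$. The expectation therefore equals
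\[
\langle\beta\otimes1,\ \Lambda\,(\alpha\otimes1)\rangle,
\]
where $\Lambda$ is the product $\widehat U_L\cdots\widehat U_1$ with each $X_i$ inserted after the early calls to pair $i$ and before the late ones.

Substitute $X_i=Y_i+Z_i$ and expand. There is one term for each $J\subseteq\{1,\dots,\ell\}$, using $Z_i$ for $i\in J$ and $Y_i$ for $i\notin J$. In this term, expand each call to a pair in $J$ as
\[
\widehat U_t=\sum_{a,a'=1}^{W}\mathbf e_a\mathbf e_{a'}^{\top}\otimes\bigl(\text{multiplication by }U_t(x)[a,a']\bigr).
\]
This produces at most $N^{|J|}$ summands. Within one summand, no operator couples $\cH_{A_i}\otimes\cH_{B_i}$ for $i\in J$ to any other tensor factor. So the summand is a product of $|J|+1$ numbers.

For $i\in J$, the number is $\langle g\otimes g_0,Z_i(f_0\otimes f)\rangle$. Here $g$ and $g_0$ are entry products of the late calls to $A_i$ and $B_i$, and $f_0$ and $f$ are entry products of the early calls to $A_i$ and $B_i$. By Lemma~\ref{lem:gate}, its absolute value is at most $2^{-b}/N$. The last number comes from applying, between two vectors of norm at most $1$, a product of contractions and of the operators $Y_i$ with $i\notin J$. Its absolute value is at most $2^{-(\ell-|J|)w/4}$.

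Summing over the summands and over $J$ gives the bound $(2^{-w/4}+2^{-b})^\ell$. Finally, $2^{-w/4}+2^{-b}\le2^{1-w/4}\le2^{-w/5}$.
\end{proof}

\section{Formulas}\label{sec:formulas}

In this section and the next, $d,C\ge1$ and $m,M,b$ are integers satisfying
\begin{equation}\label{eq:params}
m=2^{6d+10}C,\qquad M\ge m,\qquad b\ge(2m)^d .
\end{equation}
We use the formula with $m_1=\dots=m_{d-1}=m$ and $m_d=M$. It has $k=2M(2m)^{d-1}$ leaves. Put $\theta_j=(4/3)^j$.

\begin{theorem}\label{thm:corr}
Let $F$ be the value of the root. Every program $\Phi$ on the root with width $2^{Cb}$ and cost less than $\theta_d$ satisfies
\[
\bigl|\Ex[(-1)^{|F|}\,\Phi]\bigr|\le2^{-Mb/45}.
\]
\end{theorem}

\begin{proof}
Put $W_j=2^{2^{d-j}Cb}$ and $w_j=b/32^{d-j}$. Put $\delta_0=0$, and $\delta_j=2^{-m_jw_j/45}$ for $j\ge1$. We prove the following claim by induction on $j$.
\begin{quote}
If $v$ has height $j$, $\Phi$ is a program on $v$ of width $W_j$ and cost less than $\theta_j$, and $|u|\ge w_j$, then $|\Ex[\chi_u(F_v)\Phi]|\le\delta_j$.
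\end{quote}
The theorem is the case $j=d$ with $u=11\cdots1$.

For $j=0$ the cost is less than $1$, so $\Phi$ reads nothing and is constant. Since $u\ne0$, the expectation is zero.

Let $j\ge1$ and $w=|u|$. By \eqref{eq:params}, $b\ge32^d$, so $w\ge w_1\ge32$. Call a pair of children of $v$ \emph{cheap} if its calls have total cost less than $3\theta_{j-1}$. By Lemma~\ref{lem:cost}(c), all the calls together cost less than $2m_j\theta_j=\frac83m_j\theta_{j-1}$. So fewer than $\frac89m_j$ pairs fail to be cheap, and the number $\ell$ of cheap pairs is more than $m_j/9$.

It suffices to prove the bound for each fixed assignment to the leaves outside the cheap pairs. Under such an assignment, $\chi_u(F_v)$ is a fixed sign times the product of $\chi_u(F_{A_i}\wedge F_{B_i})$ over the cheap pairs. The calls to the other pairs become constant contractions. We absorb them into $\alpha$ or into adjacent calls, which changes neither the read sequence nor the cost of any remaining call.

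By Lemma~\ref{lem:cost}(a), a cheap pair receives at most $r=\lfloor3\theta_{j-1}\rfloor$ calls. With $N=W_j^{2r}$,
\[
\lg N\le6\cdot2^{j-1}\cdot2^{d-j}Cb=3\cdot2^dCb .
\]
Split the calls to each cheap pair by Lemma~\ref{lem:split} with $\theta=\theta_{j-1}$. This may exchange the names $A_i$ and $B_i$, which is harmless because $\wedge$ is commutative. Let $f,f'$ be entry products of the late calls to $A_i$, or of the early calls to $B_i$. By Lemma~\ref{lem:entries}, $ff'$ is a program on that child with width $W_j^2=W_{j-1}$ and cost less than $\theta_{j-1}$. Also, $|c|\ge w/32$ implies $|c|\ge w_{j-1}$. By induction, the left side of \eqref{eq:blind} is at most $\delta_{j-1}$.

If $j=1$ this is zero. If $j\ge2$, then $m_{j-1}=m$ and
\[
\lg\frac1{\delta_{j-1}}\ \ge\ \frac{mb}{45\cdot32^d}\ \ge\ 22\cdot2^dCb\ \ge\ 3b+2+3\lg N .
\]
In both cases \eqref{eq:blind} holds. Lemma~\ref{lem:interleave} now bounds the correlation by $2^{-\ell w/5}\le2^{-m_jw_j/45}=\delta_j$.
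\end{proof}

\section{Machines}\label{sec:machines}

A program reads its leaves in a fixed order, while a machine may choose its route according to the data. We bridge this gap by summing over all routes. The operands are long enough that the number of routes is negligible compared with the bound of Theorem~\ref{thm:corr}.

\subsection{Laying Out the Input}

Let $N_h$ be the number of nodes of height $h$, and let $g_h=kb/N_h$. This is $b$ times the number of leaves under one such node. We write a node of height $h$ as a \emph{margin} of $g_h+1$ blanks, then its body, then a second margin of $g_h+1$ blanks. The body of a leaf is its $b$ bits. The body of any other node is the postfix expression
\[
A_1\ B_1\ {\wedge}\ \ A_2\ B_2\ {\wedge}\ {\oplus}\ \ \cdots\ \ A_{m_h}\ B_{m_h}\ {\wedge}\ {\oplus},
\]
with the children written recursively. There are $k-1$ operators and at most $2k$ nodes, so the total length is at most
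\[
kb+k+2(d+1)kb+4k\le(2d+4)kb .
\]
For $n\ge(2d+4)kb$, we append blanks to reach length $n$ and call the result a \emph{layout}. Layouts differ only in the bits of their leaves. By induction on $h$, evaluating a node of height $h$ keeps at most $2h+1$ operands on the stack.

\subsection{From Runs to Programs}

\begin{theorem}\label{thm:machine}
Assume \eqref{eq:params}, and let $n\ge(2d+4)kb$. Suppose that a randomized machine with time $T$, space $S$, and energy $E$ computes the parity of $|F|$ with probability at least $2/3$ on every layout. If
\[
T\le\theta_dkb/6\qquad\text{and}\qquad S+2\lg(n+2)\le Cb,
\]
then $E\ge Mb/45$.
\end{theorem}

\begin{proof}
We may assume $E<n$, as $Mb\le n$. By averaging, we may also assume that the machine is deterministic and is correct on at least $2/3$ of the layouts. Writing its answer as a sign $\operatorname{out}(x)$, we have $\Ex[(-1)^{|F|}\operatorname{out}]\ge1/3$.

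\emph{Choosing cuts.}
A margin of a node of height $h$ contains $g_h$ boundaries between two of its blanks. Choose one such boundary in every margin, and call it a \emph{cut}. Let $\operatorname{cr}_x(v)$ be the number of times that the head crosses the two cuts of node $v$ on input $x$. Writing $h(v)$ for the height of $v$, define
\[
\operatorname{load}(x)=\sum_v\frac{\operatorname{cr}_x(v)}{N_{h(v)}}=\frac1{kb}\sum_vg_{h(v)}\operatorname{cr}_x(v).
\]
If the cuts are chosen uniformly, then the expectation of $g_{h(v)}\operatorname{cr}_x(v)$ is the number of steps that cross a boundary inside the margins of $v$. All margins are disjoint, so the expected load is at most $T/(kb)\le\theta_d/6$. Fix cuts for which the average load over $x$ is at most $\theta_d/6$. Call $x$ \emph{light} if its load is less than $\theta_d$. At most $1/6$ of the layouts are not light, so
\begin{equation}\label{eq:light}
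\Ex\bigl[(-1)^{|F|}\operatorname{out}\cdot\mathbf 1_{\text{light}}\bigr]\ge1/6 .
\end{equation}

\emph{Counting routes.}
The cuts divide the tape into \emph{regions}. Each region contains at most one leaf, and the cells on both sides of every cut are blank. The \emph{route} of a run is the sequence of regions that it visits. The route determines the load. A light run crosses cuts at most $k\cdot\operatorname{load}(x)<k\theta_d$ times, each time going left or right, so there are at most $2^{k\theta_d+1}$ light routes.

Let $\omega$ list, in order, the leaves in the regions of a light route. The leaves under $v$ are exactly those between the two cuts of $v$. Each maximal run of $\omega$ under $v$ therefore begins with its own crossing of one of these cuts. Thus $r_\omega(v)\le\operatorname{cr}_x(v)$, and $\cost(\omega)<\theta_d$.

A \emph{state} is a pair $(\xi,e)$, where $\xi$ is a configuration and the integer $0\le e\le E$ records the energy spent so far. There are at most $(n+2)^22^S\le2^{Cb}$ states. Partition the light inputs into \emph{classes} according to their route and final state. There are at most $2^{k\theta_d+1+Cb}$ classes, and the answer is constant on each.

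\emph{Building a program.}
Fix a class, with final state $(\xi_*,e_*)$. For the $t$th crossing of its route, which enters a region $\rho$, define a matrix $G_t$ indexed by states. Put
\[
G_t[(\xi',e'),(\xi,e)]=2^{-(e'-e)/2}
\]
if the following three conditions hold, and make the entry zero otherwise.
\begin{enumerate}
\item The step from $\xi$ makes this crossing. In particular, the head of $\xi$ is outside $\rho$.
\item The run from $\xi$ then stays in $\rho$ until $\xi'$, at which it either halts or is about to leave $\rho$.
\item The steps from $\xi$ to $\xi'$ have total energy $e'-e$.
\end{enumerate}
These steps, and the in-degrees of the configurations that they enter, depend only on the symbols in $\rho$ and on the adjacent blanks. So $G_t$ is a function of the leaf in $\rho$, and is constant if $\rho$ has no leaf.

We claim that $G_t$ is a contraction. By determinism, each column has at most one nonzero entry. The rows therefore have disjoint supports, and it suffices to show that each row has norm at most $1$. Fix a row $(\xi',e')$. Walk backward from $\xi'$, choosing a uniformly random predecessor at each step, and stop as soon as the head is outside $\rho$ or there is no predecessor. If column $(\xi,e)$ has a nonzero entry in this row, then the walk stops at $\xi$ with probability at least $2^{-(e'-e)}$, by the definition of energy. Each $\xi$ occurs with at most one $e$, and the events for different $\xi$ are disjoint. So the squares of the entries in the row sum to at most $1$, as claimed.

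The run starts in a region without a leaf. Let $(\xi_0,e_0)$ be its last state before it first leaves that region or halts; this is the same for every layout. Let $\alpha$ be $2^{-e_0/2}$ times the basis vector of $(\xi_0,e_0)$, and let $\beta$ be the basis vector of $(\xi_*,e_*)$. The product of the $G_t$ follows the run for as long as it agrees with the route, and vanishes otherwise. We obtain a program $\Phi$ of width $2^{Cb}$ and cost less than $\theta_d$, which equals $2^{-e_*/2}$ on the class and $0$ elsewhere. By Theorem~\ref{thm:corr},
\[
\bigl|\Ex[(-1)^{|F|}\,\mathbf 1_{\text{class}}]\bigr|\le2^{E/2-Mb/45}.
\]

\emph{Summing over classes.}
Together with \eqref{eq:light}, this gives $1/6\le2^{k\theta_d+1+Cb}\cdot2^{E/2-Mb/45}$. Hence
\[
E/2\ \ge\ Mb/45-k\theta_d-Cb-4 .
\]
By \eqref{eq:params}, $k\theta_d=M(2m)^d\theta_d/m\le Mb/180$, and $Cb+4\le5Cb\le Mb/180$. So $E/2\ge Mb/90$.
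\end{proof}

\section{Trade-offs}\label{sec:tradeoffs}

Throughout this section, let $K=\min(s,n/s)$.

\subsection{The Lower Bound}

\begin{theorem}\label{thm:main}
There is an absolute constant $c_0\ge1$ with the following property. Let $\lg n\le s\le n$ and $p,\sigma\ge2$, and suppose that $R=(p\sigma)^{c_0\lg p}$ is at most $K$. Then every randomized machine that decides $\Eval_s$ on inputs of length $n$, in time $pn$ and space $\sigma s$, has energy at least $n/R$.
\end{theorem}

\begin{proof}
Let $d$ be the least positive integer with $\theta_d\ge12(2d+4)p$, so that $d=O(\lg p)$. Put
\[
b=\Bigl\lfloor\frac{s}{2d+1}\Bigr\rfloor,\qquad C=\bigl\lceil2(2d+1)(\sigma+4)\bigr\rceil,\qquad m=2^{6d+10}C .
\]
Then $m=(p\sigma)^{O(1)}$, so we can choose the constant $c_0$ to guarantee
\[
R\ge180(2d+4)(2m)^d .
\]
Since $s\ge R$, we have $b\ge(2m)^d$ and $b\ge s/(2(2d+1))$. It follows that
\[
Cb\ge(\sigma+4)s\ge\sigma s+2\lg(n+2).
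\]

Let $M$ be the largest integer such that $k=2M(2m)^{d-1}$ satisfies $(2d+4)kb\le n$. Since $(2d+4)(2m)^db\le Rs\le n$, we have $M\ge m$. Thus \eqref{eq:params} holds. By maximality $n\le2(2d+4)kb$, and so $pn\le\theta_dkb/6$.

Every layout is well formed and needs at most $(2d+1)b\le s$ bits of stack. It therefore belongs to $\Eval_s$ exactly when $|F|$ is odd. Theorem~\ref{thm:machine} applies and gives
\[
E\ \ge\ \frac{Mb}{45}\ =\ \frac{kb}{90(2m)^{d-1}}\ \ge\ \frac{n}{180(2d+4)(2m)^{d-1}}\ \ge\ \frac nR .\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:separation}
Let $s$ be constructible, with $\lg n\le s=o(n)$. Every machine deciding $\Eval_s$ in time $O(n)$ and space $O(s)$ has energy $\Omega(n)$. In particular, $\TISP(n,s)\ne\RTISP(n,s)$.
\end{corollary}
\begin{proof}
Here $p$, $\sigma$, and $R$ are constants, while $K\to\infty$. Apply Theorem~\ref{thm:main} and Lemma~\ref{lem:eval}.
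\end{proof}

\subsection{Comparison with Bennett's Simulation}

We recall the known upper bound. Bennett \cite{Ben89,LS90} divides a computation with space $s$ into segments of $\Theta(s)$ steps. For integers $\kappa\ge2$ and $h\ge1$, his procedure starts from a stored configuration, or checkpoint, and reversibly adds the checkpoint that lies $\kappa^h$ segments later. It takes time $O((2\kappa-1)^hs)$, uses $O(\kappa h)$ registers of $O(s)$ bits, and leaves no other garbage. Following \cite{LV96,LTV98}, one can then erase the older checkpoint and repeat. This gives the following statement, which is not new.

\begin{theorem}[\cite{Ben89,LS90,LV96}]\label{thm:bennett}
Let a language be in $\TISP(n,s)$, where $s\ge\lg n$. Let $\kappa\ge2$ and $h\ge1$ be integers, and put $\ell=\lceil n/(\kappa^hs)\rceil$. Then the language is decided by a machine with time $O(\ell(2\kappa)^hs)$, space $O(\kappa hs)$, and energy $O((\ell-1)s)$.
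\end{theorem}

The energy is zero once $\kappa^h\ge n/s$. Our first comparison shows that the overheads needed to reach this point cannot be much improved.

\begin{corollary}\label{cor:product}
Let $s=n^\alpha$ for a constant $0<\alpha<1$, rounded so as to be constructible. Consider zero-energy machines for $\Eval_s$ with time $pn$ and space $\sigma s$, where $p,\sigma\ge2$.
\begin{enumerate}
\item The least possible value of $p\sigma$ is $2^{\Theta(\sqrt{\lg n})}$.
\item For each sufficiently large constant $p$, the least possible value of $\sigma$ is $n^{\Theta(1/\lg p)}$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main}, zero energy forces $c_0\lg p\cdot\lg(p\sigma)>\lg K$, and $\lg K=\Theta(\lg n)$. Both lower bounds follow. For the upper bounds, apply Theorem~\ref{thm:bennett} with $\kappa=\lceil(n/s)^{1/h}\rceil$, so that $\ell=1$. Take $h=\lceil\sqrt{\lg n}\,\rceil$ for the first part, and $h=\lfloor\lg p\rfloor-O(1)$ for the second.
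\end{proof}

When the overheads are too small to reach zero energy, the two theorems determine how much energy remains.

\begin{corollary}\label{cor:tight}
Let $s$ be constructible. There is a constant $p_0$ such that, whenever $p_0\le p\le\sigma$ and $\sigma^{2c_0\lg p}\le K$, the least energy needed to decide $\Eval_s$ in time $pn$ and space $\sigma s$ is $n/\sigma^{\Theta(\lg p)}$.
\end{corollary}
\begin{proof}
The lower bound is Theorem~\ref{thm:main}, since $p\sigma\le\sigma^2$. For the upper bound, take $h=\lfloor\lg p\rfloor-O(1)$ and $\kappa=\Theta(\sigma/h)$ in Theorem~\ref{thm:bennett}, with constants chosen to meet the time and space bounds. For large $p_0$ we have $\sqrt\sigma\le\kappa\le\sigma$, so $\kappa^h\le K\le n/s$. The time is $O(2^hn)$, and the energy is $O(n/\kappa^h)=n/\sigma^{\Omega(\lg p)}$.
\end{proof}

\section{Future Directions}\label{sec:future}

The most important next step is to change the access to the input. Our proof needs the sequential tape: each pair below the root has at most $b$ leaves, so a machine with random access could log and unroll it one bit position at a time. Is there a decision problem that separates the two classes at linear time with random-access input? The case $s\ge n$ is also open, and it is the relevant one for the graph algorithms of \cite{DLMT16}.

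Several quantitative gaps remain. For zero energy and constant space overhead, we prove a time overhead of only $2^{\Omega(\sqrt{\lg K})}$, although no polynomial-time general simulation is known there. The width in Theorem~\ref{thm:corr} squares at every level, so a polynomial lower bound would need a new idea. For logarithmic space, our bound on $p\sigma$ is $2^{\Omega(\sqrt{\lg\lg n})}$, far from Bennett's $2^{O(\sqrt{\lg n})}$. Corollary~\ref{cor:product} also does not bound the space--time product of machines that use much less than $s$ space and correspondingly more time.

Finally, Theorem~\ref{thm:corr} concerns arbitrary contractions, not only those that come from classical machines. It may therefore lead to unconditional bounds on the cost of removing intermediate measurements from quantum algorithms, to complement the black-box bounds of \cite{Zha24}. The obstacle is that Section~\ref{sec:machines} does not handle a head that moves in superposition.

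\end{document}
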